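\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{const}[theo]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\Zl}{\Z_\ell}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\aj}{\mathrm{aj}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\pig}{\pi^{\mathrm{geo}}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tS}{\widetilde S}
\newcommand{\tC}{\widetilde C}
\newcommand{\cC}{\widetilde{\mathcal C}}
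\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Products with supersingular curves]{Abel--Jacobi maps and Kato homology of products with supersingular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an arbitrary smooth projective variety over $\overline{\F}_p$ and let $B$ be a supersingular curve. For every prime $\ell\ne p$ we determine the images of the first two $\ell$-adic invariants of zero-cycles on $X$ over the function field of $B$. The main result says that the Abel--Jacobi map onto the transcendental part of $H_1(B)\otimes H_2(X)\otimes\Ql/\Zl$ is surjective. The cycles come from a parity argument on a quotient variety, and the Tate conjecture is not assumed. We deduce an analogue of Mumford's theorem over a field of transcendence degree one, the infinitude of many Griffiths groups over $\overline{\F}_p$, a formula for the second Kato homology of $B\times X$, and a local-global principle for zero-cycles.
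\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Over a finite field, Kato homology with coefficients prime to the characteristic is a combinatorial invariant. Kerz and Saito \cite{KS1}, \cite{KS2} identified it with weight homology and used this to compute the dual complexes of quotient singularities. Over the algebraic closure $k=\overline{\F}_p$ it is not understood even in degree two. For a smooth projective variety $Z$ of dimension $e$ and a prime $\ell\neq p$, put $H_i(Z)=H^{2e-i}(Z,\Zl(e))$. Up to a twist, the $\ell$-adic Kato homology in degree two is
\[
KH_2(Z)=\mathrm{Coker}\bigl(\CH_1(Z)\otimes\Zl\to H_2(Z)(-1)\bigr).
\]
Schoen \cite{Sc1} proved that this group is torsion free if the Tate conjecture holds for all surfaces over finite fields. Under similar hypotheses he studied the surjectivity of the $\ell$-adic Abel--Jacobi map \cite{Sc2}. Both questions ask for curves of a kind that need not exist over larger fields. In this paper we construct such curves unconditionally on products $B\times X$, where $B$ is a supersingular curve and nothing is assumed about $X$.

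A model case is the product of an elliptic curve $B$ and an Enriques surface $X$, for $\ell=2$. Here
\[
H_1(B)\otimes H_1(X)\simeq(\Z/2)^2\;\subset\; H_2(B\times X).
\]
Benoist and Ottem \cite{BO} showed that over $\mathbb C$ this group contains non-algebraic classes when $B$ is very general. We will see that over $k$ it consists of algebraic classes when $B$ is supersingular.

\medbreak

Our setting is the following. Let $X$ be a connected smooth projective variety over $k$. Let $B$ be a smooth projective curve of genus $g>0$ whose Jacobian $J(B)$ is supersingular, and put $K=k(B)$. Choose a field of definition $\F_q$, with arithmetic Frobenius $\sigma$. We use two modules attached to $X$:
\begin{itemize}
\item $H_1(X)^{\sss}$ is the set of $u\in H_1(X)$ with $\sigma^{2n}u=q^nu$ for some $n>0$. It contains the torsion of $H_1(X)$, and $H_1(X)/H_1(X)^{\sss}$ is torsion free.
\item $T_X$ is the largest torsion free quotient of $H_2(X)$ in which the image of $H_2(C)$ is zero for every curve $C\to X$. For a surface its rank is $b_2(X)-\rho(X)$.
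\end{itemize}
The group $A_0(X_K)$ of classes of zero-cycles of degree zero carries two successive invariants (see \S\ref{inv}):
\[
\cl: A_0(X_K)\to\Hom(H_1(B),H_1(X)),\qquad
\aj:\mathrm{Ker}(\cl)\to\Hom(H_1(B),T_X)\otimes\Ql/\Zl .
\]
They are K\"unneth components of the cycle class and of the Abel--Jacobi class of a one-cycle on $B\times X$.

\begin{theo}\label{thmA}
For every $X$ and every $\ell\ne p$, the map $\aj$ is surjective.
\end{theo}

\begin{theo}\label{thmB}
For every $X$ and every $\ell\ne p$, the $\Zl$-module generated by the image of $\cl$ is $\Hom(H_1(B),H_1(X)^{\sss})$.
\end{theo}

Theorem \ref{thmA} shows that the single field $K$ detects all of the transcendental second cohomology of $X$. In Bloch's form of Mumford's theorem \cite{Bl} this role is played by a universal domain.

\begin{coro}\label{corA}
\begin{itemize}
\item[(1)] The kernel of $A_0(X_K)\to\Alb_X(K)$ has a quotient isomorphic to $(\Ql/\Zl)^{2g\cdot\mathrm{rk}\,T_X}$.
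\item[(2)] Assume that $\sigma$ has an eigenvalue $\lambda$ on $H_2(X)\otimes\Ql$ such that $\lambda/\sqrt q$ is not an algebraic integer (e.g.\ $X$ is an ordinary K3 surface). Then the Griffiths group of one-cycles on $B\times X$, formed with $\ell$-adic homological equivalence, has $\Ql/\Zl$ as a quotient.
\end{itemize}
\end{coro}

Theorem \ref{thmB} computes Kato homology in degree two.

\begin{coro}\label{corB}
There is an isomorphism
\[
KH_2(B\times X)\simeq KH_2(X)\oplus\Hom\bigl(H_1(B),H_1(X)/H_1(X)^{\sss}\bigr).
\]
In particular $KH_2(B_1\times\dots\times B_m\times X)$ is torsion free for every surface $X$ and all supersingular curves $B_1,\dots,B_m$.
\end{coro}

It also gives the following case of the local-global conjecture for zero-cycles of Colliot-Th\'el\`ene \cite[Conjecture 2.2]{CT}.

\begin{coro}\label{corC}
There is a finite field $\F_1$ of definition of $X$ and $B$ with the following property. Let $\F/\F_1$ be finite and put $L=\F(B)$, $d=\dim X$. Let $z_v\in\CH_0(X_{L_v})$, for $v$ running over the places of $L$, be a family orthogonal to $\Br(X_L)\{\ell\}$. Then for every $n$ there is $z\in\CH_0(X_L)$ which has the same class as $z_v$ in $H^{2d}(X_{L_v},\mu_{\ell^n}^{\otimes d})$ for all $v$.
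\end{coro}

The closest earlier results known to us are these.
\begin{itemize}
\item Schoen \cite{Sc1}, \cite{Sc2} introduced the method of finding Tate classes on members of a linear system by the Chebotarev density theorem. For general varieties his results depend on the Tate conjecture. He obtained unconditional results for special varieties built from elliptic curves and elliptic surfaces.
\item Scavia and Suzuki \cite{SS} refined this method. They treat the cube of the Fermat cubic curve unconditionally. They also treat liftable varieties for almost all $\ell$, assuming the Tate conjecture for surfaces.
\item Colliot-Th\'el\`ene and Scavia \cite{CS} studied the product of a curve and a surface with trivial $\CH_0$ over a finite field. Their hypotheses on the Galois action are not stable under extension of the field.
\end{itemize}
Our results fall short of an unconditional form of Schoen's theorem. The argument needs $B$ to be supersingular, it says nothing at the prime $p$, and it does not determine Kato homology in degrees greater than two.

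\medbreak

We turn to the idea of the proof. By Tate's theorem on abelian varieties, a curve $C\to X$ gives a zero-cycle on $X_K$ whenever $\sqrt q$ is an eigenvalue of Frobenius on $H_1(C)$. In a family of curves with full symplectic monodromy nothing forces this eigenvalue. We therefore change the type of the monodromy group.

Take a curve $B_0$ with a finite group $G$ which acts absolutely irreducibly on $M=H_1(B_0)$. Let $V$ be a simply connected variety with a free action of $G$, and let $X^G$ be the product of copies of $X$ indexed by $G$. We consider complete intersection curves $C$ in the quotient
\[
\begin{CD}
\tC @>>> \tY=X^G\times B_0\times V @>>> X\\
@VVV @VVV\\
C @>>> Y=\tY/G .
\end{CD}
\]
The module $\Hom_G(M,H_1(\tC))$ is orthogonal of even rank. The part coming from $\tY$ has odd rank, because the factor $B_0$ contributes exactly one. So the vanishing part is orthogonal of odd rank, and every Frobenius element of determinant one fixes a vector in it. We show that the monodromy group is open in the orthogonal group, so that this vector can be prescribed to any $\ell$-adic precision. This gives Theorem \ref{thmB}. Theorem \ref{thmA} follows once the unipotent part of the monodromy on $H_2(X,\tC)$ is also shown to be open.

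Several ingredients are borrowed. The use of the Chebotarev theorem is Schoen's. The computation of monodromy by a fourth moment is due to Larsen and Katz \cite{Ka}. The link between symplectic Artin representations and central zeros of zeta functions is classical, and the relation of such zeros to supersingular elliptic curves is the subject of \cite{Ra}.

\medbreak

In \S\ref{inv} we define the two invariants and reduce the theorems to one curve $B_0$. The quotient construction is given in \S\ref{quot}. The orthogonal and unipotent parts of the monodromy are computed in \S\ref{orth} and \S\ref{unip}. The theorems are proved in \S\ref{proof} and the corollaries in \S\ref{appl}.

\section{Invariants of zero-cycles}\label{inv}

Varieties and curves are connected, smooth and projective over $k$, unless they are introduced as open subsets. For a $\Zl$-module $N$ we write $N_\Q=N\otimes\Ql$. We have $H_1(C)=T_\ell J(C)$ for a curve $C$, and $H_1(X)/\mathrm{torsion}=T_\ell\Alb_X$. We let $\F=\F_q$ be a field of definition of the objects under discussion, which we enlarge when convenient. In particular $q$ is a square and $\sigma$ acts on $H_1(B)$ as the scalar $\sqrt q$.

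We use the following theorem of Tate \cite{Ta}. For abelian varieties $A,A'$ over a finite field $\F'$,
\begin{equation}\label{tate}
\Hom_{\F'}(A,A')\otimes\Zl\xrightarrow{\ \sim\ }\Hom_{\mathrm{Gal}(k/\F')}(T_\ell A,T_\ell A').
\end{equation}

Put $P=\Hom(H_1(B),T_X)$. The eigenvalues of $\sigma$ on $P_\Q$ have absolute value $\sqrt q$. Hence for a finite extension $\F'/\F$ with Frobenius $\sigma'$, the group
\[
H^1(\F',P)=P/(\sigma'-1)P
\]
is finite, and the direct limit of these groups under restriction is $P\otimes\Ql/\Zl$. The corestriction maps are induced by the identity of $P$.

\begin{const}
The group $\CH_0(X_K)$ is the quotient of $\CH_1(B\times X)$ by the cycles supported in fibres over $B$. Let $Z$ be a one-cycle which represents $z\in A_0(X_K)$. We define $\cl(z)$ as the component of the class of $Z$ in
\[
H_1(B)\otimes H_1(X)(-1)=\Hom(H_1(B),H_1(X)).
\]
If $\cl(z)=0$, we replace $Z$ by $Z-\{b\}\times \mathrm{pr}_{X*}Z$ for some $b\in B$, after which $Z$ is homologically trivial. If it is defined over $\F'$, it has an Abel--Jacobi class in $H^1(\F',H_3(B\times X)(-1))$, see \cite[\S9]{Ja}. We denote by $\aj_{\F'}(Z)\in H^1(\F',P)$ its projection, and by $\aj(z)\in P\otimes\Ql/\Zl$ the image in the limit.

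This does not depend on $Z$. Indeed a homologically trivial cycle supported in fibres has the form $\sum_i(b_i-b)\times Z_i+\{b\}\times\sum_iZ_i$. The first sum contributes zero because the classes of the $Z_i$ vanish in $T_X(-1)$. The second contributes only to the component $H_0(B)\otimes H_3(X)$.
\end{const}

Let $f:C\to X$ be a morphism from a curve and let $\varphi\in\Hom(J(B),J(C))$, both defined over $\F'$. A curve over a finite field has a divisor of degree one. So $\varphi$ is represented by a divisor $D_\varphi$ on $B\times C$, defined over $\F'$, whose class lies in $H_1(B)\otimes H_1(C)(-1)$. Put $Z(f,\varphi)=(1\times f)_*D_\varphi$, and let $z(f,\varphi)\in A_0(X_K)$ be its generic fibre. Then
\[
\cl(z(f,\varphi))=f_*\varphi_* .
\]
Let $H_*(X,C)$ be the homology of the mapping cone of $f$, and let $K_C$ be the kernel of $H_1(C)\to H_1(X)$. Pushing out the long exact homology sequence along $H_2(X)\to T_X$, we get an extension of Galois modules
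\begin{equation}\label{ext}
0\to T_X\to E_C\to K_C\to0 .
\end{equation}

\begin{lem}\label{lem.aj}
Let $f$ be defined over $\F'$. Let $w:H_1(B)\to K_C$ be a homomorphism which commutes with $\sigma'$, and let $\tilde w:H_1(B)\to E_C$ be any lift of $w$. Then there is $\varphi\in\Hom_{\F'}(J(B),J(C))$ with $f_*\varphi_*=0$ such that
\[
\aj_{\F'}(Z(f,\varphi))=\sigma'\tilde w-\tilde w\quad\text{in }P/(\sigma'-1)P .
\]
\end{lem}

\begin{proof}
The right hand side is $\delta(w)$, where $\delta$ is the connecting map in Galois cohomology of the sequence obtained from \eqref{ext} by applying $\Hom(H_1(B),-)$. Let $N$ be the group of $\varphi\in\Hom_{\F'}(J(B),J(C))$ with $f_*\varphi_*=0$. For $\varphi\in N$, the class of $Z(f,\varphi)$ over $\F'$ is the pushforward of the class of $D_\varphi$. The Hochschild--Serre sequences for $B\times C$, $B\times X$ and the mapping cone therefore give $\aj_{\F'}(Z(f,\varphi))=\pm\delta(\varphi_*)$.

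By \eqref{tate}, $w$ lies in $\Hom_{\F'}(J(B),J(C))\otimes\Zl$. The group $N$ is obtained by taking first the kernel of the map to $\Hom(J(B),\Alb_X)$, and then the kernel of a map to the finite $\ell$-group $\Hom(H_1(B),H_1(X)_{\mathrm{tors}})$. Both operations commute with $\otimes\Zl$, so $w\in N\otimes\Zl$. Since $\delta$ is $\Zl$-linear with finite target, $\delta(w)\in\delta(N)$.
\end{proof}

Consider the following statements about the curve $B$.
\begin{itemize}
\item[$\mathbf{(A)}_B$] The classes $\aj(z(f,\varphi))$ with $f_*\varphi_*=0$ generate $P\otimes\Ql/\Zl$.
\item[$\mathbf{(C)}_B$] The classes $\cl(z(f,\varphi))$ generate the $\Zl$-module $\Hom(H_1(B),H_1(X)^{\sss})$.
\end{itemize}
Every class $\cl(z)$ commutes with a power of $\sigma$, so it takes values in $H_1(X)^{\sss}$. Thus $\mathbf{(A)}_B$ and $\mathbf{(C)}_B$ imply Theorems \ref{thmA} and \ref{thmB}.

\begin{lem}\label{lem.red}
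If $\mathbf{(A)}_{B_0}$ and $\mathbf{(C)}_{B_0}$ hold for one supersingular curve $B_0$ of positive genus, they hold for all supersingular curves $B$.
\end{lem}

\begin{proof}
Let $\psi\in\Hom(J(B),J(B_0))$. Replacing $\varphi$ by $\varphi\psi$ composes both invariants with $\psi_*$; for $\aj$ this follows from its description by $\delta$. Frobenius acts by the same scalar on $H_1(B)$ and $H_1(B_0)$. So by \eqref{tate} the maps $\psi_*$ generate $\Hom(H_1(B),H_1(B_0))$. Finally, every homomorphism from $H_1(B)$ to a $\Zl$-module is a sum of homomorphisms which factor through the nonzero free module $H_1(B_0)$.
\end{proof}

\section{The quotient construction}\label{quot}

\begin{lem}\label{lem.B0}
There is a curve $B_0$ of positive genus with an action of a finite group $G$ such that $H_1(B_0)_\Q$ is an absolutely irreducible representation of $G$. Such a curve is supersingular.
\end{lem}

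\begin{proof}
For $p=2$ take the elliptic curve $y^2+y=x^3$ and its automorphism group. This group is non-abelian and acts faithfully on a space of dimension two.

For $p>2$ take $y^2=x^p-x$, and let $G$ consist of the maps $(x,y)\mapsto(b^2x+c,by)$ with $b^2\in\F_p^\times$ and $c\in\F_p$. The quotient by the subgroup of translations is rational, so only nontrivial characters of $\F_p$ occur in $H_1(B_0)_\Q$. The group $G$ permutes these characters transitively, and $\dim H_1(B_0)_\Q=p-1$. Hence each occurs once, and the representation is absolutely irreducible.

Over a field of definition of the action, Frobenius commutes with $G$. It is therefore a scalar, and $B_0$ is supersingular.
\end{proof}

Until the end of \S\ref{proof} we take $B=B_0$. We write $M=H_1(B_0)$, so that $P=\Hom(M,T_X)$. The rank $r$ of $M$ is even, and $M^G=0$.

\begin{const}
By \cite[Proposition 15]{Se} there is a complete intersection surface $V$ on which $G$ acts freely. It satisfies $H_1(V)=0$. Let $G$ act on $X^G=\prod_{h\in G}X$ by permuting the factors, and put
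\[
\tY=X^G\times B_0\times V,\qquad Y=\tY/G .
\]
The diagonal action is free, so $Y$ is smooth and projective. Let $f:\tY\to X$ be the projection to the factor with index $1\in G$. We use the same letter for its restrictions.

Let $S\subset Y$ be a smooth surface cut out by very ample divisors, and let $\tS\subset\tY$ be its preimage. By the weak Lefschetz theorem $\tS$ is connected, and
\begin{equation}\label{lef}
H_1(\tS)=\bigl(\Zl[G]\otimes H_1(X)\bigr)\oplus M,\qquad
\Ql[G]\otimes H^2(X,\Ql)\hookrightarrow H^2(\tS,\Ql).
\end{equation}
Let $\mathcal L$ be the $m$-th power of a very ample line bundle on $S$, where $m\ge3$ is large. Put $\bP=|\mathcal L|$, and let $U\subset\bP$ be the open set of smooth members $C_s$. The preimage $\tC_s\subset\tS$ is a smooth ample divisor. So it is connected, and $H_1(\tC_s)\to H_1(\tS)$ is surjective.

We take $\F$ so large that all of this, including the action of $G$, is defined over $\F$. Fix a base point in $U(k)$, with curves $C$ and $\tC$. Put $\pi=\pi_1(U_\F)$ and $\pig=\pi_1(U)$. The group $\pi$ acts on
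\[
\Lambda=\Hom_G(M,H_1(\tC))\qquad\text{and}\qquad
W=\mathrm{Ker}\bigl(\Lambda\to\Hom_G(M,H_1(\tS))\bigr).
\]
\end{const}

\begin{lem}\label{lem.parity}
The space $\Lambda_\Q$ has a $\pi$-invariant nondegenerate symmetric bilinear form, and $\Lambda_\Q=W_\Q\oplus W_\Q^\perp$. The space $W_\Q^\perp$ maps isomorphically to $\Hom_G(M,H_1(\tS))_\Q$. The rank of $W$ is odd, and it is at least $5$ for large $m$.
\end{lem}

\begin{proof}
The Weil pairings on $M$ and $H_1(\tC)$ are alternating and $G$-invariant, with values in $\Zl(1)$. They induce a nondegenerate symmetric form on $\Hom(M,H_1(\tC))_\Q$ with values in $\Ql$, which stays nondegenerate on the $G$-invariants. The kernel of $H_1(\tC)_\Q\to H_1(\tS)_\Q$ is the rational Tate module of a $G$-stable abelian subvariety of $J(\tC)$. So the Weil pairing is nondegenerate on it. This proves the first two assertions.

Let $g_C$ be the genus of $C$. Since $G$ acts freely on $\tC$, the Lefschetz fixed point formula gives $H_1(\tC)_\Q\simeq\Ql^2\oplus\Ql[G]^{2g_C-2}$. Together with \eqref{lef} and Lemma \ref{lem.B0} this gives
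\[
\mathrm{rk}\,W=r(2g_C-2)-r\,b_1(X)-1 .
\]
This number is odd because $r$ is even, and it tends to infinity with $m$.
\end{proof}

\section{Orthogonal monodromy}\label{orth}

\begin{prop}\label{prop.open}
The image $\Gamma$ of $\pig$ in $\mathrm O(W_\Q)$ is open.
\end{prop}

We use Deligne's results \cite[3.3.1, 3.4.1]{De}: the bounds on weights of cohomology with compact support, and the geometric semisimplicity of pure lisse sheaves. The sheaf defined by $W_\Q$ is pure of weight zero.

\begin{lem}\label{lem.moment}
The space of $\pig$-invariants in $W_\Q^{\otimes4}$ has dimension at most $3$.
\end{lem}

\begin{proof}
Fix an embedding $\overline{\Q}_\ell\subset\mathbb C$. Let $\F'/\F$ be an extension with $Q$ elements. In this proof traces are those of geometric Frobenius over $\F'$, and implied constants do not depend on $\F'$.

Let $\cF$ be the lisse $\Ql$-sheaf on $S$ attached to the $G$-covering $\tS\to S$ and the module $M_\Q$, with its Galois action. It is pure of weight $-1$. Its trace at $x\in S(\F')$ is $Q^{-1/2}\chi(x)$, where $\chi(x)\in\Z$ is a value of the character of $M$. Since $M_\Q$ is self-dual and absolutely irreducible as a representation of $G$,
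\begin{equation}\label{chi2}
\sum_{x\in S(\F')}\chi(x)^2=Q^2+O(Q^{3/2}).
\end{equation}
The dual of $\Lambda_\Q$ is $H^1(C,\cF)$, and the dual of $W_\Q^\perp$ is $H^1(S,\cF)$. Let $a$ be the trace on $H^1(S,\cF)$. We have $H^0(S,\cF)=H^4(S,\cF)=0$, and $H^3(S,\cF)\simeq H^1(S,\cF)(-1)$ by the hard Lefschetz theorem for $\tS$. The trace formula on $S$ therefore gives
\[
a=-Q^{-3/2}\sum_{x\in S(\F')}\chi(x)+O(Q^{-1/2}).
\]

For $s\in U(\F')$ let $t(s)$ be the trace on $W_\Q\simeq W_\Q^\vee$. It is real, since this sheaf is self-dual of weight zero. Let $F\in H^0(S_{\F'},\mathcal L)$ be an equation of $C_s$. Put $\xi_x(F)=1-1/Q$ if $F(x)=0$, and $\xi_x(F)=-1/Q$ otherwise. Since $H^0(C_s,\cF)=H^2(C_s,\cF)=0$, the trace formula on $C_s$ gives
\[
t(s)=-u(F)+O(Q^{-1/2}),\qquad\text{where}\quad
u(F)=Q^{-1/2}\sum_{x\in S(\F')}\chi(x)\xi_x(F).
\]

Now let $F$ be uniformly distributed in all of $H^0(S_{\F'},\mathcal L)$. As $m\ge3$, evaluation at four distinct rational points is surjective. So any four of the variables $\xi_x$ are independent. They have mean zero, and their second and fourth moments are at most $1/Q$. By \eqref{chi2} the mean of $u^4$ is at most
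\[
Q^{-2}\Bigl(3Q^{-2}\bigl(\sum_x\chi(x)^2\bigr)^2+Q^{-1}\sum_x\chi(x)^4\Bigr)=3+o(1).
\]
The equations of smooth curves have density $1-o(1)$. Hence the mean of $t(s)^4$ over $U(\F')$ is also at most $3+o(1)$.

By the trace formula on $U$ and Deligne's bounds, this mean differs by $o(1)$ from the trace on the $\pig$-coinvariants of $W_\Q^{\otimes4}$. The eigenvalues on that space have absolute value one, so they all tend to $1$ along a suitable sequence of fields $\F'$. Its dimension is therefore at most $3$. By semisimplicity the same holds for the invariants.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.open}]
The representation $W_\Q\otimes W_\Q$ of $\Gamma$ is semisimple. It is the direct sum of three nonzero subrepresentations: the line spanned by the form, the traceless symmetric tensors, and $\bigwedge^2W_\Q\simeq\mathfrak{so}(W_\Q)$. Its endomorphism algebra has dimension at most $3$ by Lemma \ref{lem.moment}, so all three are irreducible. The Lie algebra of the compact $\ell$-adic Lie group $\Gamma$ is a subrepresentation of $\mathfrak{so}(W_\Q)$. Hence $\Gamma$ is either open or finite.

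Suppose that $\Gamma$ is finite. A general line $D\subset\bP$ is a Lefschetz pencil \cite[Expos\'e XVII]{SGA7}, and $\pi_1(D\cap U)\to\Gamma$ is surjective by Bertini's irreducibility theorem. The singular members of the pencil are nodal, and so are their \'etale coverings in $\tS$. The local monodromies on $H_1(\tC)$ are therefore unipotent, and they have trivial image in the finite group $\Gamma$. Since $D$ is simply connected, $\Gamma$ is trivial. This contradicts Lemma \ref{lem.moment}.
\end{proof}

The parity of the rank enters through the next lemma.

\begin{lem}\label{lem.fixed}
Let $w\in W_\Q$ be non-isotropic.
\begin{itemize}
\item[(1)] There is $\gamma\in\pig$ which fixes $w$ and acts on $W_\Q$ with determinant one and with $1$ as a simple eigenvalue.
\item[(2)] For any such $\gamma$, every $\gamma'\in\pi$ close to $\gamma$ fixes a vector $w'\in W_\Q$ which tends to $w$ as $\gamma'$ tends to $\gamma$.
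\end{itemize}
\end{lem}

\begin{proof}
(1) The space $w^\perp\subset W_\Q$ has even dimension. So the elements of the connected algebraic group $\mathrm{SO}(w^\perp)$ without eigenvalue $1$ form a Zariski open set, which contains $-1$. The group $\Gamma\cap\mathrm{SO}(w^\perp)$ is open, hence Zariski dense, and so it meets this set.

(2) An element $\gamma'$ close to $\gamma$ has determinant one. A special orthogonal transformation in odd dimension has the eigenvalue $1$. So the characteristic polynomial of $\gamma'$ is $(T-1)h(T)$, where $h$ depends continuously on $\gamma'$ and $h(1)\ne0$. Put $w'=h(\gamma')w/h(1)$.
\end{proof}

\section{Unipotent monodromy}\label{unip}

We have $W\subset\Hom(M,K_{\tC})$. Let $\cE$ be the preimage of $W$ in $\Hom(M,E_{\tC})$. The extensions \eqref{ext} for the curves $\tC_s$ form an exact sequence of lisse sheaves on $U_\F$. So we obtain an extension of $\pi$-modules
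\begin{equation}\label{extW}
0\to P\to\cE\to W\to0 ,
\end{equation}
where $\pig$ acts trivially on $P$. An element of $\pig$ which is trivial on $W$ acts on $\cE$ by $\tilde w\mapsto\tilde w+\nu(w)$ for some $\nu\in\Hom(W,P)$, where $w$ is the image of $\tilde w$. These $\nu$ form a $\Zl$-submodule $R\subset\Hom(W,P)$.

\begin{prop}\label{prop.unip}
The submodule $R$ has finite index in $\Hom(W,P)$.
\end{prop}

\begin{lem}\label{lem.NL}
The image of $H^2(\tS,\tC;\Ql)^{\pig}$ in $H^2(\tS,\Ql)$ lies in the span of the classes of divisors.
\end{lem}

\begin{proof}
We omit the coefficients $\Ql$. Let $I\subset\tS\times\bP$ be the incidence variety, which is a projective bundle over $\tS$. Let $\cC\subset I$ be the part over $U$. By the weak Lefschetz theorem $H^i(\tS,\tC_s)=0$ for $i\le1$. The Leray spectral sequence over $U$ then gives
\[
H^2(\tS\times U,\cC)=H^2(\tS,\tC)^{\pig}.
\]
So a class $\alpha$ in the image is the K\"unneth component in $H^2(\tS)$ of some
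\[
\beta\in\mathrm{Ker}\bigl(H^2(\tS\times U)\to H^2(\cC)\bigr).
\]
This kernel is stable under Frobenius and $\alpha$ has weight $2$. So we may take $\beta$ of weight $2$.

Since $H^1(\bP)=0$, the space $H^1(U)$ is pure of weight $2$, and $H^1(\tS)\otimes H^1(U)$ is pure of weight $3$. The weight $2$ part of $H^2(U)$ is spanned by the hyperplane class $\eta$. Therefore $\beta=\alpha+c\eta$ with $c\in\Ql$. The class $\alpha+c\eta$ on $I$ vanishes on the open subset $\cC$, so it is a linear combination of classes of divisors. By the projective bundle formula the same is true of $\alpha$ on $\tS$.
\end{proof}

\begin{lem}\label{lem.nonsplit}
No nonzero linear form on $P_\Q$ extends to a $\pig$-invariant linear form on $\cE_\Q$.
\end{lem}

\begin{proof}
A linear form on $P_\Q$ is an element $\theta\in M\otimes H^2(X,\Ql)$ which vanishes on every curve in $X$. Suppose that it has an invariant extension. Compose this extension with
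\[
\Hom(M,H_2(\tS,\tC))_\Q\to\Hom_G(M,H_2(\tS,\tC))_\Q\xrightarrow{\ f_*\ }\cE_\Q ,
\]
where the first map is the average over $G$. We obtain a $\pig$-invariant element of $M\otimes H^2(\tS,\tC;\Ql)$. Its image in $M\otimes H^2(\tS,\Ql)$ is
\[
\theta'=\frac1{|G|}\sum_{h\in G}h(f^*\theta).
\]
By Lemma \ref{lem.NL}, $\theta'$ lies in $M\otimes\mathrm{NS}(\tS)\otimes\Ql$. It also vanishes on every curve in $\tS$. The intersection form on $\mathrm{NS}(\tS)\otimes\Ql$ is nondegenerate, so $\theta'=0$. By \eqref{lef} the terms of the sum lie in linearly independent subspaces, and $f^*$ is injective. Hence $\theta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.unip}]
The space $R_\Q$ is stable under $\Gamma$, and $W_\Q$ is an absolutely irreducible representation of $\Gamma$ by Proposition \ref{prop.open}. So $R_\Q=\Hom(W_\Q,P')$ for a subspace $P'\subset P_\Q$. Suppose that $P'\ne P_\Q$, and choose a linear form $\theta\ne0$ which kills $P'$. The pushout
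\[
0\to\Ql\to\cE_\theta\to W_\Q\to0
\]
of \eqref{extW} along $\theta$ is then a sequence of representations of $\Gamma$. The Lie algebra $\mathfrak{so}(W_\Q)$ of $\Gamma$ is semisimple and has no invariants in $W_\Q^\vee$. So there is a unique $\mathfrak{so}(W_\Q)$-invariant retraction $\cE_\theta\to\Ql$. Being unique, it is $\Gamma$-invariant. This contradicts Lemma \ref{lem.nonsplit}.
\end{proof}

\section{Proof of the main theorems}\label{proof}

By Lemma \ref{lem.red} it suffices to prove $\mathbf{(A)}_{B_0}$ and $\mathbf{(C)}_{B_0}$.

We use the Chebotarev density theorem in the following form. Let $\F'/\F$ be finite. A point $s\in U(k)$, together with a path in $U$ from $s$ to the base point, defines an element of $\pi_1(U_{\F'})$, namely the Frobenius of the field $\F'(s)$. These elements are dense in $\pi_1(U_{\F'})$. The path identifies $\Lambda$, $W$ and $\cE$ with the corresponding modules for $\tC_s$. These identifications respect the map to $\Hom_G(M,H_1(\tS))$ and the inclusion of $P$.

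\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\tau\in\Hom(M,H_1(X)^{\sss})$. After enlarging $\F$ we may assume that $\tau$ commutes with $\sigma$. Let $i:H_1(X)\to H_1(\tS)$ be the inclusion of the summand with index $1\in G$ in \eqref{lef}. Since $M$ is free, $i\tau$ lifts to a homomorphism $\lambda_0:M\to H_1(\tC)$. Put
\[
\lambda=\sum_{h\in G}h\lambda_0h^{-1}\in\Lambda .
\]
The image of $\lambda$ in $\Hom_G(M,H_1(\tS))$ is $\sum_hh\,i\tau\,h^{-1}$, which commutes with $\sigma$. We have $f_*\lambda=\tau$, because $f_*hi=0$ for $h\neq1$.

Write $\lambda=a+w$ with $a\in W_\Q^\perp$ and $w\in W_\Q$. By Lemma \ref{lem.parity}, $a$ is fixed by $\pi$. After adding an element of $W$ to $\lambda$ we may assume that $w$ is non-isotropic. Choose $\gamma$ as in Lemma \ref{lem.fixed}. Then choose a point $s$ whose Frobenius $\gamma'$ is so close to $\gamma$ that it fixes a vector $w'$ with $w'-w\in W$. The element
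\[
\lambda'=a+w'=\lambda+(w'-w)
\]
lies in $\Lambda$, is fixed by $\gamma'$, and satisfies $f_*\lambda'=\tau$. By \eqref{tate} it belongs to $\Hom(J(B_0),J(\tC_s))\otimes\Zl$. This proves $\mathbf{(C)}_{B_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose a primitive non-isotropic vector $w\in W$ and a lift $\tilde w\in\cE$. By Proposition \ref{prop.unip} there is an integer $c$ such that
\begin{equation}\label{lc}
\{\nu(w)\mid\nu\in R\}\supset\ell^cP .
\end{equation}
For $\gamma\in\pig$ as in Lemma \ref{lem.fixed}(1), put $t(\gamma)=\gamma\tilde w-\tilde w\in P$.

Let $\F'/\F$ be any finite extension. Let $A_{\F'}\subset H^1(\F',P)$ be the subgroup generated by the classes
\[
\aj_{\F'}\bigl(N_{\F''/\F'}Z(f,\varphi)\bigr)=\mathrm{cores}_{\F''/\F'}\,\aj_{\F''}(Z(f,\varphi)),
\]
where $\F''/\F'$ is finite, the pair $(f,\varphi)$ is defined over $\F''$, and $f_*\varphi_*=0$.

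We claim that $A_{\F'}$ contains the class of $t(\gamma)$. Take a point $s$ whose Frobenius $\gamma'\in\pi_1(U_{\F'})$ is close to $\gamma$. By Lemma \ref{lem.fixed}(2), $\gamma'$ fixes a vector $w'\in W$ close to $w$. Lift it to an element $\tilde w'\in\cE$ close to $\tilde w$. Lemma \ref{lem.aj}, applied to $\tC_s$ over $\F''=\F'(s)$, shows that $A_{\F'}$ contains the class of $\gamma'\tilde w'-\tilde w'$. This element of $P$ is as close to $t(\gamma)$ as we like, and $H^1(\F',P)$ is a finite quotient of $P$. The claim follows.

Let $\gamma_\nu\in\pig$ be trivial on $W$ and induce $\nu\in R$. Then $\gamma_\nu\gamma$ also satisfies the conditions of Lemma \ref{lem.fixed}(1), and
\[
t(\gamma_\nu\gamma)=t(\gamma)+\nu(w).
\]
By the claim and \eqref{lc} we get $A_{\F'}\supset\ell^cH^1(\F',P)$, where $c$ does not depend on $\F'$. The direct limit $P\otimes\Ql/\Zl$ is divisible, so it is the union of the images of the groups $A_{\F'}$. Over $k$, a norm $N_{\F''/\F'}Z(f,\varphi)$ is a sum of conjugate cycles of the same form. This proves $\mathbf{(A)}_{B_0}$.
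\end{proof}

\section{Applications}\label{appl}

From now on $B$ is again an arbitrary supersingular curve of positive genus.

\begin{proof}[Proof of Corollary \ref{corA}]
(1) Let $\mathcal T$ be the kernel of $A_0(X_K)\to\Alb_X(K)$. If $\cl(z)=0$, the image of $z$ in $\Alb_X(K)$ lies in $\Alb_X(k)$. The group $A_0(X)$ maps onto $\Alb_X(k)$, and both invariants vanish on it. So by Theorem \ref{thmA}, $\aj$ is surjective on $\mathcal T\cap\mathrm{Ker}(\cl)$. Its target is divisible, so this surjection extends to $\mathcal T$.

(2) Let $P'\subset P$ be the saturated submodule which corresponds to the eigenvalues of $\sigma$ that are algebraic integers. The number $\lambda/q$ is not a root of unity, so $\lambda$ is an eigenvalue on $T_X$. Hence $\lambda/\sqrt q$ is an eigenvalue on $P$, and $P'\ne P$.

An algebraically trivial one-cycle on $B\times X$ is the image of a divisor of degree zero on a curve $C$ under a correspondence. So its Abel--Jacobi class comes from a homomorphism $H_1(C)\to P$ which commutes with a power of $\sigma$. The eigenvalues of Frobenius on $H_1(C)$ are algebraic integers, so this homomorphism takes values in $P'$. By Theorem \ref{thmA} the Griffiths group maps onto $(P/P')\otimes\Ql/\Zl$.
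\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The K\"unneth formula gives
\[
H_2(B\times X)(-1)=\Zl\oplus\Hom(H_1(B),H_1(X))\oplus H_2(X)(-1).
\]
The first summand is generated by the class of $B\times\{x\}$. The last component of the class of a cycle $Z$ is the class of $\{b\}\times\mathrm{pr}_{X*}Z$. So the module of algebraic classes is the direct sum of its three components, and the middle one is given by Theorem \ref{thmB}. For a surface, the Kummer sequence gives $KH_2(X)=T_\ell\Br(X)$, which is torsion free. The last assertion follows by induction on $m$.
\end{proof}

The final argument follows the duality method of Saito \cite{Sa} and Colliot-Th\'el\`ene \cite[\S3]{CT}.

\begin{proof}[Proof of Corollary \ref{corC}]
Put $A=H_1(X)$. By Theorem \ref{thmB} there are finitely many cycles whose classes generate $\Hom(H_1(B),H_1(X)^{\sss})$. Choose $\F_1$ so that these cycles and a point $x_0\in X$ are defined over it. Let $\F/\F_1$ be finite, with Frobenius $\sigma$.

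The cycle class on $B_\F\times X_\F$ and the Leray spectral sequence over $B_\F$ give a map $c:A_0(X_L)\to H^1(B_\F,A)$. There is an exact sequence
\[
0\to H^1(\F,A)\to H^1(B_\F,A)\to\Hom_\sigma(H_1(B),A)\to0 .
\]
The group $A_0(X_\F)$ maps onto $H^1(\F,A)$ by the surjectivity of the reciprocity map in Lang's unramified class field theory \cite{La}. Every element of the last term takes values in $H_1(X)^{\sss}$. By the choice of $\F_1$, the image of $c$ therefore generates $H^1(B_\F,A)$ over $\Zl$.

Now let $(z_v)$ be orthogonal to $\Br(X_L)\{\ell\}$. Orthogonality to $\Br(L)\{\ell\}$ shows that all $z_v$ have the same degree. After subtracting a multiple of $x_0$ we may assume that this degree is zero. Extend $z_v$ to a cycle over the valuation ring of $L_v$, and let $\F(v)$ be the residue field. By proper base change we obtain a class $a_v\in H^1(\F(v),A)$, which determines the cycle class of $z_v$.

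The Cartier dual of $A/\ell^j$ is $H^1(X,\mu_{\ell^j})$. By means of the point $x_0$, each element of $H^1(L,H^1(X,\mu_{\ell^j}))$ defines a Brauer class on $X_L$. Up to sign, the Brauer--Manin pairing of this class with $(z_v)$ is the sum of its local Tate pairings with the $a_v$. By the Poitou--Tate sequence \cite[I.4.10]{Mi}, the family $(a_v\bmod\ell^j)$ comes from an element of $H^1(L,A/\ell^j)$. This element is unramified everywhere, so it lies in the finite group $H^1(B_\F,A/\ell^j)$.

An inverse limit of nonempty finite sets is nonempty. Hence there is $a\in H^1(B_\F,A)$ which restricts to $a_v$ for all $v$. Any $z\in A_0(X_L)$ with $c(z)-a\in\ell^nH^1(B_\F,A)$ has the required property.
\end{proof}

\end{document}
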